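\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\on}{\operatorname}
\newcommand{\ul}{\underline}
\newcommand{\ol}{\overline}
\newcommand{\ti}{\widetilde}
\newcommand{\eps}{\epsilon}
\newcommand{\pt}{\on{pt}}
\newcommand{\tr}{\on{tr}}
\newcommand{\ad}{\on{ad}}
\newcommand{\ind}{\on{ind}}
\newcommand{\area}{\on{area}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Bor}{\on{Bor}^r_{2+1}}
\newcommand{\Symp}{\on{Symp}^{\#}}
\newcommand{\Don}{\on{Don}^{\#}}
\newcommand{\Fuk}{\on{Fuk}^{\#}}
\newcommand{\Floer}{\on{Floer}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
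\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Floer field theory for disconnected surfaces]{Floer field theory for disconnected surfaces\\ and closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the connected Floer field theory of Wehrheim and Woodward to a symmetric monoidal field theory in $2+1$ dimensions, in every rank $r\ge 2$ and over the integers. It is defined on all surfaces whose components have degree coprime to $r$ and on all bordisms between them, provided that each closed component contains such a surface. In particular, the quilted Floer cohomology of a closed three-manifold is independent of the surface along which the manifold is cut. This was known in rank two through the Atiyah--Floer conjecture. Our proof does not use instantons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Instanton Floer homology attaches a group to a closed three-manifold with a bundle that has no reducible flat connections. Donaldson and Fukaya proposed that these groups are part of a field theory whose value on a surface $X$ is the Fukaya category of the moduli space $M(X)$ of flat connections; see \cite{fuk:cat}. Wehrheim and Woodward \cite{ww} built a theory of this kind by symplectic methods, for $U(r)$-bundles of degree coprime to $r$. Their main result \cite[Theorem 4.2.1]{ww} is a functor from \emph{connected} surfaces and \emph{connected} bordisms to $\Z_4$-graded $A_\infty$ categories, with functors taken up to homotopy and grading shift. Such a theory has no product axiom and no traces. A closed three-manifold $Y$ receives a group $HF(Y,X)$ only after it is cut along a surface $X$ of coprime degree, and Cerf theory compares these groups only for homologous surfaces \cite[Section 4.3]{ww}.

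In this paper we remove the connectedness hypotheses and the dependence on $X$. Call a surface \emph{admissible} if each of its components has degree coprime to $r$. Theorem \ref{main} constructs a symmetric monoidal functor
\[ \Phi:\Bor\to\Floer \]
from admissible surfaces and their bordisms to symplectic manifolds and Floer-theoretic isomorphism classes of generalized Lagrangian correspondences. Neither surfaces nor bordisms need be connected, and the degrees may vary from one component to another. The only condition on a bordism is that each closed component contains a connected admissible surface. Passing to extended Fukaya categories gives functors
\[ \Phi(Y):\Fuk(M(X_-))\to\Fuk(M(X_+)) \]
which satisfy the composition law for gluing along any admissible surface, and which recover those of \cite{ww} in the connected case. For closed manifolds we obtain (Corollary \ref{cyclic})
\begin{equation}\label{introiso}
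HF(Y,X)\cong HF(Y,X')
\end{equation}
as relatively $\Z_4$-graded abelian groups, for \emph{any} two connected admissible surfaces in $Y$. They may have different degrees and may intersect essentially.

The closest earlier results are in rank two and rely on the anti-self-duality equation. Daemi, Fukaya and Lipyanskiy \cite[Theorem 2 and Corollary 1]{dfl} identified the Lagrangian Floer homology of an admissible splitting with instanton homology, and deduced that it is independent of the splitting. The fibered case is due to Dostoglou and Salamon \cite{ds}. Fukaya \cite{fuk:cat} has announced a gauge-theoretic construction for $SO(3)$-bundles over three-manifolds with possibly disconnected boundary. In higher rank, \eqref{introiso} is predicted by the quilted Atiyah--Floer conjecture, studied by Duncan \cite{duncan}, which to our knowledge is open. The framed rank two theories of Manolescu--Woodward \cite{mw}, Cazassus \cite{caz:nat} and Horton \cite{horton}, and the cobordism maps of Wuebben \cite{wue}, go in a different direction.

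There are three difficulties. First, a single handle joining two admissible surfaces need not produce an admissible surface, so we replace elementary bordisms by larger pieces. Second, when a three-manifold is glued to itself, its moduli space is a finite \emph{covering} of the fiber product of the moduli spaces of the pieces. We record these coverings in coefficient systems and prove a composition theorem for multiply covered compositions. Third, if $X$ and $X'$ have non-zero intersection product, no decomposition of $Y$ contains both. Here we take the connected sum of $Y$ with a manifold containing an admissible surface of large genus, which is disjoint from both. A Leray--Hirsch theorem shows that the connected sum multiplies the action-filtered Floer cohomology by a fixed graded group, in a range of degrees that grows with the genus. That factor can then be cancelled.

Several of the tools have precedents. Lekili and Lipyanskiy \cite{ll} treat embedded composition by means of a distinguished Floer cocycle and an action filtration, and Perutz \cite{perutz} proves a Gysin sequence for spherically fibered coisotropics. Theorem \ref{comp} builds on both ideas. Multiply covered compositions were also considered in unpublished work of Wehrheim and Woodward referred to in \cite{ww:comp}. Our use of connected sums is suggested by Fukaya's connected sum theorem \cite{fuk:sum} and by Borel approximations in equivariant Floer theory \cite{caz:eq,sc}.

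As in \cite{ww}, the invariants are isomorphism classes up to grading shift. We do not construct maps for four-dimensional bordisms, treat surfaces of non-coprime degree, or compare with instanton homology.

The paper is organized as follows. Section \ref{s:top} is topological, Section \ref{s:mod} constructs the correspondences, and Section \ref{s:floer} contains the Floer theory and the main theorem.

\section{Field theories via Heegaard splittings}\label{s:top}

\subsection{Field theories}

Fix $r\ge2$. Surfaces and three-manifolds are compact and oriented, and carry a principal $U(r)$-bundle which we omit from the notation. Surfaces are closed. An isomorphism is an orientation-preserving diffeomorphism with a lift to the bundles. The lifts matter, since a gauge transformation whose determinant is not null-homotopic acts on $M(X)$ by tensoring with an $r$-torsion line bundle. We understand the bordisms of \cite{ww} to carry bundles as well.

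\begin{definition}{\rm (Admissible bordism category)}
A surface is \emph{admissible} if the degree of each component is coprime to $r$. A three-manifold is \emph{admissible} if its boundary is admissible and each closed component contains a connected admissible surface. The category $\Bor$ has admissible surfaces as objects and admissible bordisms, up to isomorphism relative to the boundary, as morphisms. It is symmetric monoidal under disjoint union. A \emph{field theory} is a symmetric monoidal functor on $\Bor$.
\end{definition}

Composition preserves admissibility, because a newly formed closed component contains a component of the gluing surface. The degrees of the boundary components of a three-manifold add up to zero. Hence a non-empty admissible boundary of a connected manifold has at least two components, and a connected admissible surface in a closed connected manifold does not separate. We write $\ol X$ for $X$ with reversed orientation, and $Y_\Sigma$ for $Y$ cut along $\Sigma$.

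\subsection{Decompositions into blocks}

A \emph{compression body} is a connected manifold $C$ obtained from $\Sigma\times[0,1]$, with $\Sigma\neq\emptyset$, by attaching one-handles to $\Sigma\times\{1\}$. We put $\partial_-C=\Sigma\times\{0\}$. The rest $\partial_+C$ of the boundary is connected. Rearranging handles shows:
\begin{equation}\label{stack}
\parbox{.85\textwidth}{If $\partial_+C$ is glued to a component of $\partial_-D$, then $C\cup D$ is a compression body with $\partial_+(C\cup D)=\partial_+D$.}
\end{equation}

Let $Y$ be connected, with at least two boundary components, and let $X$ be one of them. A \emph{Heegaard splitting based at $X$} is a decomposition $Y=C\cup_\Theta C'$ with
\[ \partial_-C=X,\qquad \partial_-C'=\partial Y\setminus X,\qquad \Theta=\partial_+C=\partial_+C'. \]
Such splittings exist, and by the Reidemeister--Singer theorem any two become isotopic after stabilization; see \cite{rs} for manifolds with boundary. The surface $\Theta$ is homologous to $\pm X$, so it is admissible if $X$ is.

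\begin{definition}{\rm (Blocks)}\label{block}
A \emph{block} is a connected admissible three-manifold $P$ obtained from $\Sigma\times[0,1]$ by attaching one-handles, on either side, where $\Sigma$ is a non-empty admissible surface. We call $\Sigma=\Sigma\times\{\frac12\}$ the \emph{core}. We require that either every component of $\Sigma$ has genus at least two, or $\Sigma$ is connected and separates $P$.
\end{definition}

Cutting a block along its core gives compression bodies, which are again blocks.

Let $\mathcal C$ be a rigid symmetric monoidal category with unit $\mathbf 1$. Suppose that each admissible surface $X$ is assigned an object $\Phi(X)$, so that disjoint unions go to tensor products and $\Phi(\ol X)$ is dual to $\Phi(X)$. We write $\tr_\Sigma$ for composition with the evaluation $\Phi(\Sigma)\otimes\Phi(\ol\Sigma)\to\mathbf 1$. All assignments are understood to be natural under isomorphisms.

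\begin{theorem}{\rm (Gluing via blocks)}\label{extend}
Suppose that each block $P$ is assigned a morphism $L(P):\mathbf 1\to\Phi(\partial P)$, such that
\begin{enumerate}
\item $L(X\times[0,1])$ is the coevaluation;
\item if an admissible surface $\Sigma$ cuts a block $P$ into blocks $P_i$, then $L(P)=\tr_\Sigma\bigotimes_i L(P_i)$.
\end{enumerate}
Then $L$ extends uniquely to an assignment $\Phi(Y):\mathbf 1\to\Phi(\partial Y)$ on admissible three-manifolds without closed components, which takes disjoint unions to tensor products and satisfies
\begin{equation}\label{glue}
\Phi(Y)=\tr_\Sigma\Phi(Y_\Sigma)
\end{equation}
for every admissible surface $\Sigma$ in the interior of $Y$.
\end{theorem}

\begin{proof}
Every decomposition into blocks defines a morphism by contraction. By (2), this morphism does not change when we merge blocks whose union is a block, or split a block into blocks. We may assume that $Y$ is connected. In Steps 1--3, all components of $\partial Y$ and $\Sigma$ have genus at least two.

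\emph{Step 1: Stabilization.} Define $\Phi(Y)$ by a Heegaard splitting $C\cup_\Theta C'$ based at some $X$. A stabilization has the form $(C\cup U)\cup(U'\cup C')$, where $U,U'$ are compression bodies with $U\cup U'=\Theta\times[0,1]$. Split off $U$ and $U'$, merge them, and apply (1). This shows that the morphism depends at most on $X$.

\emph{Step 2: Change of base.} Let $X'$ be another boundary component. Split the block $C'$ by a Heegaard splitting $D\cup D'$ based at $X'$. Then $\Theta\subset\partial_-D'$, so $C\cup D'$ is a compression body by \eqref{stack}. Merging gives the splitting $D\cup(D'\cup C)$ of $Y$, which is based at $X'$. So $\Phi(Y)$ is well defined, and by (2) it equals $L(Y)$ if $Y$ is a block.

\emph{Step 3: Gluing.} By induction we may take $\Sigma$ connected. Suppose first that $Y_\Sigma$ is connected. Choose a splitting $C\cup_\Theta C'$ of $Y_\Sigma$ based at a component $X$ of $\partial Y$. Both copies of $\Sigma$ lie in $\partial_-C'$, and gluing them turns $C'$ into a block $P$. Split $P=D\cup D'$ by a Heegaard splitting based at $\Theta$, and merge $C$ with $D$. The result is a Heegaard splitting of $Y$ based at $X$, which proves \eqref{glue}.

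Suppose next that $Y_\Sigma=Y_1\sqcup Y_2$. Choose a splitting $C_1\cup_{\Theta_1}C_1'$ of $Y_1$ based at a component $X\ne\Sigma$, and a splitting $C_2\cup_{\Theta_2}C_2'$ of $Y_2$ based at $\Sigma$. Merge $C_1'\cup_\Sigma C_2$, which is a block with core $\partial_-C_1'$. Split it as $D\cup D'$ based at $\Theta_1$. By \eqref{stack}, $(C_1\cup D)\cup(D'\cup C_2')$ is a Heegaard splitting of $Y$ based at $X$. Again \eqref{glue} follows.

\emph{Step 4: Spheres and tori.} For each boundary component $T$ of genus at most one, let $U_T\subset Y$ be a collar of $T$ together with two trivial one-handles. This is a block, unique up to isotopy. Let $Y^\circ$ be the closure of the complement of the $U_T$. Define $\Phi(Y)$ by contracting $\Phi(Y^\circ)$ with the $L(U_T)$. By (2) we still have $\Phi=L$ on blocks.

If $\Sigma$ is connected of genus at least two, then \eqref{glue} follows from Step 3 for $Y^\circ$. If $\Sigma$ is a sphere or a torus, then $Y^\circ$ is the union of $(Y_\Sigma)^\circ$ and the block $U=U_\Sigma\cup_\Sigma U_{\ol\Sigma}$ along surfaces of genus at least two. Step 3 applies to this union, and $\Phi(U)=L(U)=\tr_\Sigma(L(U_\Sigma)\otimes L(U_{\ol\Sigma}))$. This gives \eqref{glue}. Uniqueness holds because we have cut every $Y$ into blocks.
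\end{proof}

For a connected admissible surface $X$ in a closed connected manifold $Y$, put $\Phi(Y,X)=\tr_X\Phi(Y_X)$. Applying \eqref{glue} to $Y_X$ gives the following.

\begin{corollary}{\rm (Disjoint surfaces)}\label{disjoint}
If $X$ is a component of an admissible surface $\Sigma\subset Y$, then $\Phi(Y,X)=\tr_\Sigma\Phi(Y_\Sigma)$. In particular, $\Phi(Y,X)=\Phi(Y,X')$ if $X$ and $X'$ are disjoint.
\end{corollary}

\section{Central curvature connections}\label{s:mod}

Let $G=SU(r)$, let $Z$ be its center, and let $\ol G=G/Z$.

\subsection{The symplectic category}

\begin{definition}{\rm (Marked manifolds and branes)}\label{brane}
\begin{enumerate}
\item A \emph{marked manifold} is a compact symplectic manifold $(M,\omega)$, simply connected or empty, with $c_1$ even and $[\omega]=2c_1$, together with a class $b\in H^2(M;\Z_2)$ and a principal $\ol G^k$-bundle $R\to M$ for some $k\ge0$. The group $\Gamma=G^k$ acts on $R$ with stabilizer $A=Z^k$.
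\item A \emph{brane} from $M_0$ to $M_1$ is a compact Lagrangian $L\subset M_0^-\times M_1$, connected or empty, with a finite covering
\[ \ti L\to(R_0\times R_1)|_L . \]
We require that $\pi_1(L)$ is finite, that $L$ admits a $\Z_4$-grading, that $w_2(L)=(b_0+b_1)|_L$, and that every loop in $\ti L$ projects to a contractible loop in $L$.
\item A \emph{generalized brane} $\ul L$ is a composable sequence of branes.
\end{enumerate}
\end{definition}

Branes are monotone and relatively spin, with Maslov numbers in $4\Z$. Since $\Gamma_0\times\Gamma_1$ is simply connected, its action lifts uniquely to $\ti L$. So each fiber $S_L$ of the covering is a finite $A_0\times A_1$-set. The \emph{identity brane} is the diagonal $\Delta$ with the covering $R\times\Gamma\to(R\times R)|_\Delta$, $(\rho,\gamma)\mapsto(\rho,\gamma\rho)$.

For composable branes $L_{01},L_{12}$, put
\[ F=L_{01}\times_{M_1}L_{12},\qquad \ti F=(\ti L_{01}\times_{R_1}\ti L_{12})/\Gamma_1 . \]
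Then $\ti F$ covers the pullback of $R_0\times R_2$ to $F$, with fiber $S_F=(S_{L_{01}}\times S_{L_{12}})/A_1$.

\begin{definition}{\rm (Symplectic category)}
A brane $L_{02}$ is the \emph{covering composition} of $L_{01}$ and $L_{12}$ if
\begin{enumerate}
\item the fiber product $F$ is transverse, and connected or empty;
\item the projection of $F$ to $M_0\times M_2$ is a finite covering of $L_{02}$;
\item $\ti F$ and $\ti L_{02}$ are isomorphic coverings of $(R_0\times R_2)|_{L_{02}}$.
\end{enumerate}
The objects of $\Symp$ are marked manifolds. Its morphisms are generalized branes, modulo the equivalence relation generated by replacing two consecutive branes by their covering composition. Composition is concatenation.
\end{definition}

\begin{lemma}\label{rigid}
The category $\Symp$ is rigid symmetric monoidal under Cartesian product, and the dual of $M$ is $M^-$.
\end{lemma}

\begin{proof}
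Define $\ul L\times\ul L'$ to be the concatenation of $\ul L\times\Delta$ and $\Delta\times\ul L'$. Products with $\Delta$ preserve covering compositions. Take the identity brane, with its factors moved to one side, as evaluation and coevaluation, and take graphs of permutations as symmetries. The unit, interchange, symmetry and duality axioms are then embedded compositions of products of branes and diagonals; compare \cite{lbw}. The coverings agree because $(\ti L\times_R(R\times\Gamma))/\Gamma=\ti L$.
\end{proof}

\subsection{Moduli spaces for surfaces}

For a surface or three-manifold $W$, let $M(W)$ be the space of central curvature connections with fixed determinant, modulo gauge transformations of determinant one. We choose a base point and a frame on each component of a surface, and on each boundary component of a three-manifold. Let $R(W)$ be the corresponding quotient by the gauge transformations that are trivial at the base points. We write $H^j(W;\ad)$ for the cohomology with coefficients in the flat $\mathfrak{su}(r)$-bundle of a given connection.

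Let $X$ be connected and admissible, of genus $g$. We use the following facts; see \cite[Theorem 3.3.3]{ww} and its proof. Every connection has stabilizer $Z$, and $H^0(X;\ad)=H^2(X;\ad)=0$. The space $M(X)$ is empty for $g=0$ and a point for $g=1$. For $g\ge1$ it is a compact simply connected symplectic manifold with $c_1$ even. After rescaling by a constant that depends only on $r$, we have $[\omega]=2c_1$.

Thus $R(X)\to M(X)$ is a principal $\ol G$-bundle. Let $\ad_X$ be its adjoint bundle. We mark $M(X)$ by $R(X)$ and the class
\[ b(X)=(g-1)\,w_2(\ad_X). \]
For disconnected surfaces we take products.

\begin{lemma}{\rm (Topology of framed moduli spaces)}\label{framed}
Let $X$ be connected and admissible, of genus $g\ge2$.
\begin{enumerate}
\item $R(X)$ is simply connected.
\item $R(X)$ carries a $G$-equivariant line bundle $\cL_X$ on which $Z$ acts by scalar multiplication.
\item In degrees at most $2g-2$, the ring $H^*(R(X);\Z)$ is torsion-free and generated by $c_1(\cL_X)$ and classes pulled back from $M(X)$.
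\end{enumerate}
\end{lemma}

\begin{proof}
This follows from Atiyah--Bott \cite[Sections 2, 7 and 9]{ab}. Let $\mathcal B$ be the space of all connections with fixed determinant, modulo based gauge transformations of determinant one. Its stable locus is homotopy equivalent to $R(X)$. The other Harder--Narasimhan strata have real codimension at least $2(r-1)(g-1)+2\ge 2g$. So $R(X)\to\mathcal B$ is $(2g-1)$-connected. Holonomy along the one-skeleton gives a fibration
\[ \Omega G\to\mathcal B\to G^{2g}, \]
which proves (1).

Let $\mathbb U\to\mathcal B\times X$ be the universal bundle and $I$ the index of its family of Cauchy--Riemann operators. The center acts on $\det I$ with weight $d+r(1-g)$, where $d$ is the degree of $X$. So $\cL_X=(\det I)^a$, with $ad\equiv1\bmod r$, satisfies (2).

The slant products of the classes $c_i(\mathbb U)$ with $H_1(X)$ generate $H^*(G^{2g})$, and the Chern classes of $I$ restrict to generators of $H^*(\Omega G)$ \cite[Proposition 2.20 and its proof]{ab}. By Leray--Hirsch, $H^*(\mathcal B;\Z)$ is torsion-free and generated by these classes. Over $R(X)$, the center acts trivially on $\mathbb U\otimes\cL_X^{-1}$, so this bundle descends to $M(X)\times X$. The generators therefore restrict to integral polynomials in $c_1(\cL_X)$ and classes from $M(X)$.
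\end{proof}

\subsection{Moduli spaces for blocks}

For a block $P$, let $L(P)$ be the image of $M(P)$ in $M(\partial P)$, and put $\ti L(P)=R(P)$.

\begin{proposition}{\rm (Branes for blocks)}\label{blocks}
Each $L(P)$ is a brane from a point to $M(\partial P)$, and these branes satisfy conditions {\rm(1)} and {\rm(2)} of Theorem \ref{extend} in $\Symp$.
\end{proposition}

\begin{proof}
Let $\Sigma_1,\dots,\Sigma_k$ be the components of the core. Then $P$ is homotopy equivalent to the wedge of the $\Sigma_i$ and some number $n$ of circles. Hence $H^0(P;\ad)=H^2(P;\ad)=0$ for every connection, and
\begin{equation}\label{MP}
M(P)=\bigl(R(\Sigma_1)\times\dots\times R(\Sigma_k)\times G^n\bigr)/\ol G,
\end{equation}
where $\ol G$ acts on $G^n$ by conjugation. This is a compact manifold with tangent spaces $H^1(P;\ad)$. If the core is a sphere, it is empty. If the core is a torus, it is $G^n$. In all other cases Lemma \ref{framed} applies. So $M(P)$ is simply connected or empty.

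\emph{Compression bodies.} Let $P$ be a compression body with core $\partial_-P$. It is obtained from $\partial_+P$ by attaching two-handles. So $M(P)\to M(\partial_+P)$ is injective with injective derivative, and $M(P)$ embeds in $M(\partial P)$. The image is Lagrangian by Poincar\'e duality \cite[Corollary 3.2.5]{ww}, and admits a grading since it is simply connected. Over each point of it, the map $R(P)\to R(\partial P)$ is the finite covering $\Gamma/Z\to\Gamma/A$.

The adjoint bundles of all boundary components pull back to the same oriented bundle $\ad$ on $M(P)$. By \eqref{MP},
\[ TM(P)\oplus\ad\cong\bigoplus_i TM(\Sigma_i)\oplus\ad^{\oplus(k+n)} . \]
Since each $M(\Sigma_i)$ is spin, $w_2(L(P))=(k+n-1)w_2(\ad)$. If $\Sigma_i$ has genus $g_i$, then $\partial_+P$ has genus $n+\sum g_i$. So this class is the restriction of $b(\partial P)$, and $L(P)$ is a brane. For $P=X\times[0,1]$ it is the identity brane, which proves (1).

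\emph{Gluing.} Suppose that an admissible surface $\Sigma$ cuts a block $P$ into blocks $P_i$. Assume that each $L(P_i)$ is known to be a brane, finitely covered by $M(P_i)$. Let $F\subset\prod L(P_i)$ be the set on which the restrictions to the two copies of $\Sigma$ agree. The Mayer--Vietoris sequence
\[ 0\to H^1(P;\ad)\to\bigoplus_iH^1(P_i;\ad)\to H^1(\Sigma;\ad)\to0 \]
shows that $F$ is cut out transversely and that $M(P)\to F$ is a local diffeomorphism. A connection on $P$ amounts to connections on the $P_i$ and an isomorphism between their two restrictions to $\Sigma$. Hence $M(P)\to F$ is onto, and $\ti F=R(P)$. In particular $F$ is connected or empty.

Apply this first with $\Sigma$ equal to the core. The $P_i$ are then compression bodies, each $L(P_i)$ embeds in $M(\partial_+P_i)$, and $\partial P=\bigsqcup\partial_+P_i$. So the composition is embedded, $F=L(P)$ is a Lagrangian submanifold, and $M(P)$ is its finite universal covering. The projection $R(P)\to L(P)$ factors through $M(P)$, which gives the condition on loops. An embedded composition of graded correspondences is graded \cite[Section 3]{ww:quilt}. Finally
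\[ TL(P)\oplus TM(\Sigma)\cong\bigoplus_i TL(P_i), \]
and the two copies of $b(\Sigma)$ cancel, so $w_2(L(P))=b(\partial P)|_{L(P)}$. Thus $L(P)$ is a brane for every block.

Now let $\Sigma$ be arbitrary. Both $M(P)\to F$ and $M(P)\to L(P)$ are finite coverings, hence so is $F\to L(P)$. Since $\ti F=R(P)=\ti L(P)$, the brane $L(P)$ is the covering composition of $\prod L(P_i)$ with the evaluation along $\Sigma$. This proves (2).
\end{proof}

From now on $\Phi(Y)$ and $\Phi(Y,X)$ denote the morphisms in $\Symp$ provided by Theorem \ref{extend}.

\section{Functors for bordisms via quilts}\label{s:floer}

\subsection{Quilted Floer theory}\label{s:quilt}

We use monotone quilted Floer theory \cite{ww:quilt,ww:func}, with the orientations of \cite{ww:or}. Each brane is given some grading and some relative spin structure, with the classes $b$ as background. Floer complexes are cohomological. We regard them as $4$-periodic $\Z$-graded complexes, of finite rank in each degree.

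\subsubsection*{Coefficients}
Let $\ul L=(L_1,\dots,L_m)$ be a generalized brane from $M_0$ to $M_m$. Consider points of the $L_j$, joined by paths in the intermediate manifolds, with lifts of the two end points to $R_0$ and $R_m$. Lift the paths as well, and put
\[ S_{\ul L}=(S_{L_1}\times\dots\times S_{L_m})/(A_1\times\dots\times A_{m-1}). \]
The lifts of a path in $M_j$ form a connected space with fundamental group $A_j$. So $S_{\ul L}$ is a well-defined local system of finite $A_0\times A_m$-sets. We give each generator $x$ of $CF(\ul K,\ul L)$ the coefficient group
\[ \cE_x=\Hom_{A_0\times A_m}(\Z S_{\ul K},\Z S_{\ul L}). \]

The patches of the quilts that we count are disks, so they lift to the bundles $R_j$. A quilt acts on coefficients by parallel transport, composition of equivariant maps, and tensor product over the groups $A_j$. This action is independent of the lifts, locally constant on moduli spaces, and compatible with breaking. Hence the identities that are derived in \cite{ww:func,mww} from one-dimensional moduli spaces hold with these coefficients. We need the following standard consequences.

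\begin{enumerate}
\item[(Q1)] The groups $HF(\ul K,\ul L)$ are the morphism spaces of a category $\Don(M_0,M_m)$. Concatenation is a functor, and Hamiltonian isotopic objects are isomorphic \cite{ww:func}.
\item[(Q2)] For split data, the Floer complex of a product is the tensor product of the Floer complexes, compatibly with composition.
\item[(Q3)] Folding each intermediate strip along its middle line replaces $\ul L$ by the generalized brane $(\prod_{0<j<m}\Delta_{M_j},\prod L_j)$ from a point to $M_0^-\times M_m$. This preserves morphism groups and composition. In the same way, each quilted Floer complex is the Floer complex of a pair of Lagrangians in a product.
\end{enumerate}

A generalized brane $\ul K$ from a point to a point is \emph{closed}. It has a Floer complex $CF(\ul K)$ with coefficients $\Z S_{\ul K}$. If $\ul L$ is a consecutive subsequence of $\ul K$, and $\ul T$ is the transpose of the remaining part, read cyclically, then $CF(\ul K)=CF(\ul T,\ul L)$. Indeed, both coefficient groups have the set of orbits in $S_{\ul T}\times S_{\ul L}$ as a basis.

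\subsubsection*{The action filtration}
The path space of each pair is connected, and area equals Maslov index on its loops. Hence there is a real function $\nu$ on the generators, namely index minus action, which is unique up to a constant and satisfies
\[ \area(u)-\ind(u)=\nu(x)-\nu(y) \]
for every strip $u$ with input $x$ and output $y$. For triangles with inputs $x,p$ and output $y$, the three constants can be chosen so that
\begin{equation}\label{tri}
\area(u)-\ind(u)=\nu(x)+\nu(p)-\nu(y).
\end{equation}
These identities hold whether or not $u$ is holomorphic. The \emph{action} of a generator $x$ placed in degree $k$ is $k-\nu(x)$. The differential increases it.

At a degenerate intersection point, we define $\nu$ using the \emph{lowest} index that occurs among small transverse perturbations of the tangent spaces. If a closed brane $\ul K$ has intersection points, we normalize $\nu$ so that its infimum over them is zero. By compactness, the generators of every sufficiently small Hamiltonian perturbation then satisfy
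\begin{equation}\label{bounds}
-1<\nu<\nu_{\max},
\end{equation}
with a constant $\nu_{\max}$ depending only on $\ul K$.

Call $\lambda$ \emph{regular} if $\lambda+\nu(x)\notin\Z$ for all intersection points $x$. By Sard's theorem the regular values form an open dense set. For regular $\lambda$, let $HF^k_\lambda(\ul K)$ be the cohomology of the subcomplex spanned by the generators of action greater than $\lambda$. By the usual continuation argument it is independent of the perturbation, if this is small enough. For $0<\lambda<1$, \eqref{bounds} gives
\begin{equation}\label{range}
HF^k_\lambda(\ul K)=0\quad(k<0),\qquad HF^k_\lambda(\ul K)=HF^k(\ul K)\quad(k\ge\nu_{\max}+2).
\end{equation}

\subsubsection*{Clean intersections}
We use Po\'zniak's description of local Floer cohomology \cite{poz}; see \cite{schm} for orientations. Let $F$ be a component of a clean intersection. Move one Lagrangian by the flow of $\eps H$, where $f=H|_F$ is Morse and $\eps>0$ is small. For the appropriate direction of the flow, the following holds.

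\begin{enumerate}
\item[(Q4)] The generators near $F$ correspond to the critical points $p$ of $f$. Their degree is a constant plus the Morse index $i(p)$, and
\[ \nu(p)=\nu(F)+i(p)-\eps f(p)+O(\eps^2). \]
The trajectories of area $O(\eps)$ stay near $F$ and define a \emph{local complex}. Its cohomology is $H^*(F;\cO\otimes\cE)$, where $\cO$ is a rank one local system on $F$. Under this identification, local cap products are cup products.
\item[(Q5)] Suppose that $H\ge0$. The local cocycles of Morse index zero correspond to the sections $\sigma$ of $\cO\otimes\cE$. The coefficient of such a cocycle at a zero $p\in F$ of $H$ is $\pm\sigma(p)$.
\end{enumerate}

For Po\'zniak's choice of data, the local trajectories are gradient lines of $f$, so the statements on cap products and coefficients are those of Morse theory. To pass to other data, deform the almost complex structure, and deform $H$ linearly with $f$ fixed. No generators are created or destroyed. In (Q5) the zeros of $H$ remain the generators of lowest action, all of the same action, so the continuation maps for small steps preserve their coefficients.

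\subsection{Covering and fibered compositions}

We consider branes $L_{01},L_{12},L_{02}$ in two situations.
\begin{enumerate}
\item[(C)] $L_{02}$ is the covering composition of $L_{01}$ and $L_{12}$.
\item[(F)] $L_{01}$ is simply connected, embeds in $M_1$, and fibers over $M_0$ with simply connected fiber $E$. The brane $L_{12}$ is its transpose. The brane $L_{02}$ is the diagonal, with a covering whose pullback to $F=L_{01}$ is $\ti F$.
\end{enumerate}
In both cases the fiber product $F$ is clean, and $\pi:F\to L_{02}$ is a fiber bundle. Let
\[ \ul K=(\ul K_1,L_{02},\ul K_2),\qquad \ul K'=(\ul K_1,L_{01},L_{12},\ul K_2) \]
be closed generalized branes. One has intersection points if and only if the other does.

\begin{theorem}{\rm (Composition theorem)}\label{comp}
For any choice of relative spin structures, the following hold after a shift of gradings, for all $\lambda$ that are regular for $\ul K$ and $\ul K'$.
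\begin{enumerate}
\item In case {\rm(C)}, the objects $L_{02}$ and $(L_{01},L_{12})$ are isomorphic in $\Don(M_0,M_2)$, and $HF^k_\lambda(\ul K')\cong HF^k_\lambda(\ul K)$ for all $k$.
\item In case {\rm(F)}, suppose that $H^{\le n}(E;\Z)$ is free, and is spanned by products of classes restricted from $H^*(M_1)$ and $H^2(L_{01})$. Then
\[ HF^k_\lambda(\ul K')\cong\bigoplus_jHF^{k-j}_\lambda(\ul K)\otimes H^j(E;\Z)\qquad(k\le n,\ 0<\lambda<1). \]
\end{enumerate}
\end{theorem}

\begin{proof}
If $F$ is empty, all the complexes vanish. Otherwise fold as in (Q3), and put
\[ M=M_0^-\times M_2,\quad N=M_1\times M_1^-,\quad L=L_{02},\quad \Lambda=L_{01}\times L_{12}\subset N^-\times M. \]
Let $D\subset N$ be the diagonal, so that $F=\Lambda\cap(D\times M)$. The pair $L$, $(D,\Lambda)$ intersects cleanly in $F$. We set $\nu(F)=0$ and shift gradings so that the lowest degree on $F$ is zero. Let $\ul T$ be a generalized brane from a point to $M$. The intersection points of $\ul T$ with $(D,\Lambda)$ are the pairs $(x,p)$, where $x$ is an intersection point of $\ul T$ with $L$, and $p$ lies in the fiber $F_x$ of $\pi$ over the corresponding point of $L$.

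\emph{Step 1: Constant quilts have index zero.} Consider the constant triangle with inputs $x$ and $p$ and output $(x,p)$, with all three ends perturbed to their lowest index. We take tangent spaces at $p$. Choose a Lagrangian complement $D'$ to $TD$ in $TN$. For $t>0$, let $\psi_t$ act by $t$ on $TD$, by $t^{-1}$ on $D'$, and trivially on $TM$. These maps are symplectic and preserve $TD$. As $t\to0$,
\[ \psi_t(T\Lambda)\to\ell\oplus TL, \]
where $\ell\subset TN$ is Lagrangian and $\ell\cap TD=T\Lambda\cap TD=TF_x$. Here we use that $T\Lambda\cap(TD\oplus TM)=TF$ projects onto $TL$.

The dimension of the intersection at each end is constant for $t\in[0,1]$, so the index is constant. At $t=0$ the linear problem is a direct sum. One summand is a constant strip in $TN$ with the same perturbation at both ends. The other is the constant triangle for multiplication by the unit of $L$. Both have index zero.

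By \eqref{tri}, it follows that $\nu(x,p)=\nu(x)$ for all $x$ and $p$, and the degrees agree in the same way. In particular, \eqref{tri} holds with the normalizations that we have chosen for $\ul K$ and $\ul K'$.

\emph{Step 2: A cocycle.} After a small Hamiltonian isotopy, $\ul T$ is transverse to $L$, and the values $\nu(x)$ of the generators are distinct modulo $\Z$. Choose a finite set $\Pi\subset F$ with exactly one point in each component of each $F_x$. Choose $H\ge0$ on $N^-\times M$ vanishing exactly on $\Pi$, with positive definite Hessian there, and with Morse restrictions to $F$ and to each $F_x$. These choices can be made for finitely many $\ul T$ at once. Let $\Lambda_\eps$ be the perturbation of $\Lambda$ as in (Q4). The points of $\Pi$ are fixed by the flow and keep their action.

The local system $\cO$ on $F$ becomes trivial on $\ti F$. In case (F) this holds because $F$ is simply connected. In case (C), loops in $\ti F=\ti L$ are contractible in $L$, and hence in its covering space $F$. Any trivialization is invariant under the connected group $\Gamma_0\times\Gamma_2$. Pulling back functions along $S_F\to\pi^*S_L$ and multiplying by a trivialization, we obtain a section $\sigma$ of $\cO\otimes\cE$. By (C) or (F), for each $x$ the map
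\begin{equation}\label{sigma}
\bigoplus_{p\in\Pi\cap F_x}\sigma(p):\ \Z S_L\longrightarrow\bigoplus_{p\in\Pi\cap F_x}\Z S_F(p)
\end{equation}
is an equivariant isomorphism.

Let $e\in CF^0(L,(D,\Lambda_\eps))$ be the local cocycle given by $\sigma$ and (Q5). A trajectory of index one from a minimum to a critical point of Morse index $i$ has area $1-i+O(\eps)$, and $i\equiv1\bmod4$. Since the area is positive, $i=1$ and the trajectory is local. So $e$ is a Floer cocycle. All its terms have non-negative action, and only those at $\Pi$ have action zero.

\emph{Step 3: The leading term.} Composition with $e$ is a chain map
\[ \phi:CF(\ul T,L)\to CF(\ul T,(D,\Lambda_\eps)). \]
By \eqref{tri}, a triangle of index zero has area equal to the action of its output minus the actions of its inputs. So $\phi$ does not decrease action, and the part $\phi_0$ that preserves action counts constant quilts at points of $\Pi$.

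These have index zero by Step 1, since a positive definite perturbation gives the lowest index. They are regular. Indeed, an element of the kernel is a decaying holomorphic quilt in symplectic vector spaces with linear Lagrangian conditions, so it has zero energy and vanishes. To regularize the other moduli spaces we perturb the equation by an arbitrarily small amount. By Gromov compactness this does not change the counts in classes of non-positive area. Thus $\phi_0$ is given, up to signs, by composition with \eqref{sigma}.

\emph{Step 4: Case {\rm(C)}.} The fibers $F_x$ are finite, so the generators of the target are exactly the pairs $(x,p)$ with $p\in\Pi\cap F_x$. Hence $\phi_0$ is an isomorphism. Since $\phi-\phi_0$ strictly increases action, $\phi$ is an isomorphism on each subcomplex of the action filtration. Taking $\ul T$ to be the rest of $\ul K$ proves the statement on $HF_\lambda$.

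Next take two test objects, isotopic to $L$ and to $(D,\Lambda)$. Surjectivity of $\phi$ for the second gives a class $e'$ with $ee'=1$. Injectivity for the first then gives $e'e=1$. So $e$ is invertible.

\emph{Step 5: Case {\rm(F)}.} Let $\ul T$ be the rest of $\ul K$. A class in $H^*(M_1)$ acts on the target of $\phi$ by quantum cap product. A class in $H^2(L_{01})$ acts by counting strips of index two whose value at a marked point on the seam $\Lambda_\eps$ lies on a dual cycle. This is a chain map, because a bubble has Maslov index at least four and so cannot split off from a strip of index three. None of these operators decreases action.

The hypothesis lets us lift a basis of $H^{\le n}(E)$ to integral polynomials in these operators. The same polynomials give a basis on every fiber, as $L$ is connected. We obtain a chain map
\[ \Psi:CF(\ul T,L)\otimes H^{\le n}(E)\to CF(\ul T,(D,\Lambda_\eps)),\qquad x\otimes\alpha\mapsto\pm\,\alpha\cap\phi(x). \]

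By (Q4), each action in the target is within $O(\eps)$ of a unique number $k_0-\nu(x)$, with $k_0$ an integer in the degree class of $x$. Filter the target by these numbers, and the source by the action of its first factor. For small $\eps$ the map $\Psi$ is filtered. Since the $\nu(x)$ are distinct modulo $\Z$, each graded piece involves a single $x$.

On the piece $k_0-\nu(x)$, the source is $\cE_x\otimes H^{\le n}(E)$, with zero differential and with degrees raised by $k_0$. The target is the local complex of $F_x\cong E$. Because $E$ is simply connected, its cohomology is $\cE_x\otimes H^*(E)$, with the same shift, where we identify coefficients by \eqref{sigma}. By Step 3 and (Q5), $\phi$ induces an isomorphism onto $\cE_x\otimes H^0(E)$. By (Q4), $\Psi$ therefore induces an isomorphism onto $\cE_x\otimes H^{\le n}(E)$. So the cone of $\Psi$ on this piece has cohomology only in degrees greater than $k_0+n$.

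If $k_0-\nu(x)>\lambda>0$, then $k_0\ge0$ by \eqref{bounds}. The filtration is finite in each degree. Hence the cone of $\Psi$ on the subcomplexes of action greater than $\lambda$ has no cohomology in degrees at most $n$. This proves (2).
\end{proof}

\subsection{Invariants for closed three-manifolds}

Let $Y$ be closed and connected. By Theorem \ref{comp}, the Floer cohomology of a closed generalized brane representing $\Phi(Y,X)$ is well defined up to shift.

\begin{theorem}{\rm (Independence of the surface)}\label{closed}
For any connected admissible surfaces $X,X'\subset Y$, the Floer cohomologies of $\Phi(Y,X)$ and $\Phi(Y,X')$ are isomorphic up to a shift of grading.
\end{theorem}

\begin{proof}
By Corollary \ref{disjoint} we may replace each surface by a parallel copy with trivial handles added. So assume that both have genus at least two. Choose a generalized brane $\ul K_1$ representing $\Phi(Y_X)$, and let $\ul K_2$ be the evaluation on $M(X)\times M(X)^-$. Then $\ul K=(\ul K_1,\ul K_2)$ represents $\Phi(Y,X)$. Choose $\ul K'$ for $X'$ in the same way.

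For $g\ge2$, let $X_g^\pm$ be surfaces of genus $g$ and degree $\pm1$. Put
\[ Y_g=Y\,\#\,(X_g^+\times S^1)\,\#\,(X_g^-\times S^1), \]
with the bundles on the last two summands pulled back from $X_g^\pm$. In $Y_g$, the surface $X_g^+$ is disjoint from both $X$ and $X'$. So Corollary \ref{disjoint} gives
\begin{equation}\label{same}
\Phi(Y_g,X)=\Phi(Y_g,X_g^+)=\Phi(Y_g,X')\quad\text{in }\Symp .
\end{equation}

We now express the left side as a fibered composition. Let $C$ be the compression body with $\partial_-C=X\sqcup X_g^+\sqcup X_g^-$ and exactly two one-handles. The surface $\partial_+C$ has the same degree as $X$, so $C$ is a block. View $C$ as a bordism from $X$ to the rest $\Sigma$ of its boundary. Its double along $\Sigma$ is
\[ P=(X\times[0,1])\,\#\,(X_g^+\times S^1)\,\#\,(X_g^-\times S^1), \]
and inserting $P$ into $Y$ along $X$ gives $Y_g$. By \eqref{glue}, the morphism $\Phi(Y_g,X)$ is represented by
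\[ \ul K_g=\bigl(\ul K_1,\ L(C)\times\Delta,\ L(C)^t\times\Delta,\ \ul K_2\bigr). \]

By the proof of Proposition \ref{blocks}, the Lagrangian
\[ L(C)=\bigl(R(X)\times R(X_g^+)\times R(X_g^-)\bigr)/\ol G \]
is simply connected and embeds in $M(\Sigma)$. It fibers over $M(X)$ with simply connected fiber $E=R(X_g^+)\times R(X_g^-)$. On $X_g^\pm\times S^1$ the holonomy around the circle commutes with an irreducible connection, so it is central. Therefore the covering of the fiber product is
\[ R(P)=R(X\times[0,1])\times E\times Z^2 . \]
We are thus in case (F), where $L_{02}$ is the diagonal with $r^2$ copies of its standard covering.

The center acts trivially on the line bundles $\cL_{X_g^\pm}\otimes\cL_X^{-1}$. They descend to $L(C)$ and restrict to $\cL_{X_g^\pm}$ on $E$. Also $M(X_g^\pm)$ are factors of $M(\Sigma)$. By Lemma \ref{framed} and the K\"unneth formula, the hypothesis of Theorem \ref{comp}(2) holds with $n=2g-2$. Put $V^j=H^j(E;\Z)^{\oplus r^2}$. Then
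\begin{equation}\label{LH}
HF_\lambda^k(\ul K_g)\cong\bigoplus_jHF_\lambda^{k-j}(\ul K)\otimes V^j\qquad(k\le2g-2).
\end{equation}
The same formula holds for $\ul K'_g$ and $\ul K'$, with the same free groups $V^j$.

By \eqref{same}, $\ul K_g$ and $\ul K_g'$ are joined by a finite chain of covering compositions. If $\ul K$ has no intersection points, it follows that $\ul K'$ has none, and we are done. Otherwise choose $\lambda\in(0,1)$ regular for the finitely many sequences involved. Write $B^k=HF^k_\lambda(\ul K)$ and $B'^k=HF^k_\lambda(\ul K')$. Theorem \ref{comp}(1) and \eqref{LH} show that, for suitable gradings,
\[ \bigoplus_jB^{k-j}\otimes V^j\cong\bigoplus_jB'^{k-j}\otimes V^j\qquad(k\le2g-2). \]
The groups $B^k,B'^k$ are finitely generated and vanish for $k<0$, and $V^0=\Z^{r^2}$. By induction on $k$ and the classification of finitely generated abelian groups, $B^k\cong B'^k$ for $k\le2g-2$.

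Finally, $\ul K$ and $\ul K'$ do not depend on $g$, so neither do their constants $\nu_{\max}$. Take $g$ so large that $2g-2\ge\nu_{\max}+6$ for both. By \eqref{range}, $HF^k(\ul K)\cong HF^k(\ul K')$ for four consecutive values of $k$. Periodicity completes the proof.
\end{proof}

Write $HF(Y)$ for the resulting relatively $\Z_4$-graded group. Let $HF(Y,X)$ be the cyclic Floer cohomology of \cite[Definition 4.3.1]{ww}, which has untwisted coefficients.

\begin{corollary}{\rm (Cyclic Floer cohomology)}\label{cyclic}
We have $HF(Y)\cong HF(Y,X)^{\oplus r}$. In particular, $HF(Y,X)$ is independent of the connected admissible surface $X$.
\end{corollary}

\begin{proof}
If $X$ is a sphere, both sides vanish. Otherwise choose a Heegaard splitting $Y_X=C\cup_\Theta C'$ with $\Theta$ of genus at least two. If $X$ is a torus, choose it by merging the blocks of Step 4 of Theorem \ref{extend}. By embedded composition \cite{ww:comp}, $HF(Y,X)$ is the Floer cohomology of $L(C)$ and $L(C')$ in $M(X)^-\times M(\Theta)$. The group $HF(Y)$ is the Floer cohomology of the same pair, with coefficients in a local system of rank $r$ on the path space.

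Both Lagrangians are simply connected, and $L(C)\to M(X)$ has simply connected fibers. So the fundamental group of the path space is a quotient of $\pi_2(M(\Theta))$, which is $\Z$ by \cite[Section 9]{ab}. The Maslov index is injective on this group. The periodic $\Z$-graded complex is therefore a sum of shifted copies of the Floer complex of the universal cover of the path space, where the local system is trivial. This gives the isomorphism. The last claim follows from Theorem \ref{closed} by cancellation.
\end{proof}

For example, suppose that $Y$ fibers over the circle in two ways, with connected admissible fibers $X$ and $X'$. Then the monodromies acting on $M(X)$ and $M(X')$ have isomorphic fixed point Floer cohomology, in every rank.

\subsection{Floer field theory}

\begin{definition}{\rm (Floer category)}
The objects of $\Floer$ are marked manifolds. Its morphisms from $M_0$ to $M_1$ are generalized branes, up to grading shift and isomorphism in $\Don(M_0,M_1)$.
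\end{definition}

Theorem \ref{comp}(1), applied to $(L,\Delta)$, shows that these classes do not depend on the relative spin structures. Composition is well defined by (Q1). By Theorem \ref{comp}(1), $\Floer$ is a quotient of $\Symp$. By (Q2), products with $\Delta$ preserve isomorphisms. So the rigid symmetric monoidal structure of Lemma \ref{rigid} descends to $\Floer$.

Let $\Fuk(M)$ be the extended Fukaya category of \cite{mww}, with generalized branes from a point to $M$ as objects and with the coefficients of Section \ref{s:quilt}.

\begin{theorem}{\rm (Floer field theory)}\label{main}
For every $r\ge2$ there is a unique symmetric monoidal functor
\[ \Phi:\Bor\to\Floer \]
which assigns $M(X)$ to each admissible surface $X$, and $L(P)$ to each block $P$, regarded as a bordism in any way. Its value on a closed connected manifold $Y$ has Floer cohomology $HF(Y)$.

Consequently, $X\mapsto\Fuk(M(X))$ extends to a functor from $\Bor$ to $\Z_4$-graded $A_\infty$ categories over $\Z$, with $A_\infty$ functors taken up to quasi-isomorphism and grading shift.
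\end{theorem}

\begin{proof}
Let $\ul K,\ul L$ be closed generalized branes. In the quilts defining $\Don(\pt,\pt)$, the patches labelled by a point may be deleted, and the composition quilt then falls apart into three quilted strips. So $HF(\ul K,\ul L)$ is the group of homotopy classes of maps $CF(\ul K)\to CF(\ul L)$, with the usual composition. A periodic complex of finitely generated free abelian groups is determined up to homotopy equivalence by its cohomology. By Theorem \ref{closed}, the image of $\Phi(Y,X)$ in $\Floer$ is therefore independent of $X$. We take it as the value on a closed connected $Y$.

On components with boundary, use Theorem \ref{extend} and Proposition \ref{blocks}. Take products over components, and use duality to move the incoming boundary to the source. The product axiom holds by construction. Identities and symmetries are preserved because cylinders are blocks. Composing two bordisms amounts to contracting along the gluing surface. The composition law is then \eqref{glue} on the components of the composite that have boundary, and Corollary \ref{disjoint} on the closed components. Uniqueness holds because every admissible manifold can be cut into blocks, and the contractions are the values on cylinders.

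For the last statement, \cite[Theorem 1.1]{mww} provides an $A_\infty$ functor from generalized correspondences to $A_\infty$ functors between extended Fukaya categories. It takes isomorphic objects to quasi-isomorphic functors, and it takes concatenation to composition up to homotopy; see \cite{mww} and \cite[Theorem 4.1.7]{ww}. As explained in Section \ref{s:quilt}, the same holds with our coefficients. We compose $\Phi$ with this construction.
\end{proof}

\begin{remark}
\begin{enumerate}
\item {\rm (The connected theory)} An elementary bordism between connected admissible surfaces is a block, and its Lagrangian is that of \cite{ww}. Its coefficient set is a torsor for the copy of $Z$ at either end. So our functors preserve the objects $\ul L$ for which $S_{\ul L}$ is a point. On these objects they are the functors of \cite[Theorem 4.2.1]{ww}, formed with the background classes $b(X)$.
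\item {\rm (The product axiom)} The product axiom holds in $\Floer$. It gives $\Fuk(M(X)\times M(X'))$ as the category of $X\sqcup X'$, with the K\"unneth formula (Q2) for product objects. We do not claim that the product objects generate this category.
\end{enumerate}
\end{remark}

\end{document}
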